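# Finite-time singularities for uniformly convex gradient flows and quasilinear parabolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the gradient flow of a smooth uniformly convex functional $\int F(Du)$, for maps $\mathbb R^n\to\mathbb R^N$, can become singular from $C_c^\infty$ data if and only if $n\ge3$ and $N\ge2$. For large $N$ we construct singularities that occur for an open set of data, persist in time, and are as strong as the energy estimates allow. We also show that a single complex equation $u_t=\operatorname{div}(a(|u|^2)\nabla u)$ can form a discontinuity in every dimension $n\ge1$, which answers a question of Mooney. Finally, we determine exactly which Sobolev spaces of generalized smoothness force solutions of quasilinear systems to be continuous.

## 1. Introduction

Los, Mikhailets and Murach [LMM] prove that generalized solutions of linear Petrovskii parabolic systems are exactly as regular as their data in the scale $H^{s,s/2;\varphi}$. For second-order systems, this space is defined by the Fourier weight
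$$\varrho^s\varphi(\varrho),\qquad \varrho=(1+|\xi|^2+|\eta|)^{1/2},$$
and on cylinders by restriction. Here $\varphi\in\mathcal M$, meaning that $\varphi$ is slowly varying and $\varphi^{\pm1}$ are locally bounded on $[1,\infty)$. They also find the exact condition on $\varphi$ for solutions to be classical.

Linear theory of this kind gives classical solutions of nonlinear systems for a short time. We ask whether these solutions stay classical, for the two basic models
$$u_t=\operatorname{div}DF(Du),\tag{1}$$
$$u_t=\operatorname{div}(A(u)Du).\tag{2}$$
Here $u(x,t)\in\mathbb R^N$ and $x\in\mathbb R^n$. In (1), $F$ is *admissible*: $F\in C^\infty(\mathbb R^{N\times n})$ and $\lambda I\le D^2F\le\Lambda I$ with $\lambda>0$. In (2), $A$ is smooth and bounded with bounded derivatives, and $A(u)X\cdot X\ge\lambda|X|^2$.

Fix a smooth bounded domain $\Omega\ni0$. For each $g\in L^2(\Omega)$, equation (1) has a unique global energy solution with initial value $g$ and zero boundary values [B]. We call it the *flow of $g$*. The flow is an $L^2$ contraction and fixes $0$. If $g\in C_c^\infty(\Omega)$, it is smooth for a short time.

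### Previous results

Solutions of (1) are smooth in the interior if $N=1$ (De Giorgi, Nash [Na]) or $n\le2$ (Nečas–Šverák [NS]). In general they lie locally in $L^\infty_tW^{2,p}_x$ for some $p>2$ depending on $F$, and they are Hölder continuous if $n\le4$ [NS].

Singular *stationary* solutions, that is, singular minimizers, were found by Nečas [Ne]. Šverák and Yan [SY] found non-Lipschitz ones for $n\ge3$ and unbounded ones for $n\ge5$. Their degrees of homogeneity $\alpha$ stay away from the threshold $2-n/2$ set by the $W^{2,2}$ estimate; for $n=3$ they need $\alpha>3-\sqrt6$. We will use the following result.

**Theorem (Mooney–Savin [MS]).** *For $n=3$, $N=2$, some admissible $F$ has a nonlinear one-homogeneous Lipschitz minimizer.*

These solutions are singular from the start. To my knowledge, it was not known in any dimension whether (1) can lose regularity from smooth data. The irregular solutions in [Y] concern nonconvex $F$ and coexist with a smooth solution.

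For (2), discontinuities are known to form when $n=N\ge3$ [SJM], and when $n=2$ and $N\ge3$ [M1, M2]. Mooney [M1], [M2, §5] poses the case $n=N=2$, and in particular the complex scalar case, as open. For $n=1$, Auscher, Egert and Kosmala [AEK] recently obtained singular solutions of *linear* equations with measurable complex coefficients.

### New results

**Theorem A.**

(i) *Let $F$ be admissible and let $U\in H^1_{\rm loc}(\mathbb R^n)$ be any one-homogeneous stationary solution of (1). For every sufficiently small $T>0$ there is $g\in C_c^\infty(\Omega)$ whose flow satisfies*
$$r^{-1}u(rx,T)\to U(x)\quad\text{in }L^2_{\rm loc}\text{ as }r\to0 .$$

(ii) *The flows of all $g\in C_c^\infty(\Omega)$, for all admissible $F$, are smooth in $\Omega\times(0,\infty)$ if and only if $n\le2$ or $N=1$.*

Let $U$ be nonconstant and homogeneous of degree $\alpha$. We say that $v$ has a *singularity of type $U$* at $x_*$ if, for some $\mu>0$,
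$$\inf_{b\in\mathbb R^N}\|v-b-\mu U(\cdot-x_*)\|_{L^2(B_r(x_*))}=o(r^{\alpha+n/2})\qquad(r\to0).$$
Write $Q_r=B_r\times(-r^2,0)$.

**Theorem B.** *Let $n\ge3$ and $2-\frac n2<\alpha<\min\{1,3-\frac n2\}$. There are $N$, an admissible $F$, and a nonconstant $\alpha$-homogeneous map $U$ with the following properties.*

(i) *$U$ minimizes $\int_{B_1}F(Du)$ for its boundary values.*

(ii) *If $u$ solves (1) in $Q_1$ and $\|u-U\|_{L^2(Q_1)}$ is small enough, then $u(\cdot,0)$ has a singularity of type $U$.*

(iii) *There are $T>0$ and a nonempty open set of $g\in L^2(\Omega)$ whose flows have a singularity of type $U$ at every time $t\in[T,2T]$.*

The open set in (iii) contains $C_c^\infty$ data, by density. Parts (i) and (ii) also have elliptic content. They give minimizers with degrees arbitrarily close to the optimal value $2-n/2$, whose singularities survive all small perturbations of the boundary values.

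**Corollary.** *Let $n\ge3$, $s>2$ and $p>2$. For some $N$, some admissible $F$ and some $g\in C_c^\infty(\Omega)$, the flow has the following properties on a whole time interval: $u(t)$ is not locally Lipschitz, $u(t)\notin W^{2,p}_{\rm loc}$, and $u(t)$ is unbounded if $n\ge5$. Moreover, $u\notin H^{s,s/2;\varphi}_{\rm loc}$ for every $\varphi\in\mathcal M$.*

Flows of smooth data always lie in $H^{2,1}_{\rm loc}$, the class of generalized solutions used in [LMM] for the Dirichlet problem. So no gain in $s$ from [LMM, Theorems 5.2, 5.3] holds for all systems (1). Also, both dimension restrictions in [NS] are sharp even for smooth data.

**Theorem C.** *For every $n\ge1$ there are a smooth function $a:\mathbb R\to\mathbb C$, constant outside a compact set and with $\operatorname{Re}a>0$, and a bounded solution of*
$$u_t=\operatorname{div}\big(a(|u|^2)\nabla u\big)$$
*that is smooth on $(\mathbb R^n\times(-\infty,0])\setminus\{(0,0)\}$ and satisfies $u(x,0)=c\,e^{-in\log|x|}$ with $c\ne0$.*

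Thus $N=1$ is the only case in which all systems (2) preserve continuity.

**Theorem D.** *Let $n\ge1$, $N\ge2$, $s>0$ and $\varphi\in\mathcal M$. The following are equivalent.*

(a) *For every system (2), every weak solution in $H^{s,s/2;\varphi}(Q_1)$ is continuous on $B_1\times(-1,0]$.*

(b) *Either $s>1+\frac n2$, or $s=1+\frac n2$ and $\int_1^\infty\varphi^2(y)\,\frac{dy}y=\infty$.*

At $s=1+n/2$ and $\varphi=\log^\theta$, condition (b) reads $\theta\ge-\frac12$. The embedding into continuous functions used in [LMM] requires $\theta>\frac12$.

**Sources of the methods.** Theorem A uses topological shooting, as in blow-up constructions such as [V, MZ]. We apply it to the linear rescaling operator, so no information on the spectrum is needed. Theorem B combines the divergence-free stress approach of [SY] and an excess-decay iteration as in [AA] with two further ingredients: the telescoping identity (8), and a penalization that removes all unstable modes. Theorem C uses the spiral ansatz of [M2] and a phase-plane reduction related to that of [AEK].

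In Theorem B, $N$ depends on $n$ and $\alpha$. We do not claim stability for $N=2$.

## 2. Localization and linearization

A solution in $Q_1$ means a distributional solution $u\in L^2(Q_1)$ with $Du\in L^2(Q_r)$ for all $r<1$. The difference $w=u-v$ of two solutions of (1) solves
$$w_t=\operatorname{div}(A\,Dw),\qquad A=A^T,\quad\lambda I\le A\le\Lambda I,\tag{3}$$
where $A=\int_0^1D^2F(Dv+\sigma Dw)\,d\sigma$. For any system (3), Caccioppoli's inequality gives
$$\sup_{-r^2\le t\le0}\|w(t)\|_{L^2(B_r)}+\|Dw\|_{L^2(Q_r)}\le C_r\|w\|_{L^2(Q_1)}\qquad(r<1).\tag{4}$$
By the Aubin–Lions lemma, an $L^2(Q_1)$-bounded sequence of solutions of such systems is precompact in $L^2(Q_r)$.

**Lemma 1.** *Let $R\ge2$ and let $I=[t_0,t_1]$ have length at most $2$. Let $u,v\in C(I;L^2(B_R))\cap L^2(I;H^1(B_R))$, where $u$ solves (1) and $v_t=\operatorname{div}(DF(Dv)+G)$. Then $w=u-v$ satisfies*
$$\sup_I\|w(t)\|^2_{L^2(B_1)}\le C(\lambda,\Lambda)\Big(\|w(t_0)\|^2_{L^2(B_R)}+\int_I\!\int_{B_R}\big(e^{-2|x|}|G|^2+e^{-2R}|w|^2\big)\Big).$$

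*Proof.* Test the equation for $w$ with $\zeta^2w$, where $\zeta=e^{-|x|}-e^{-R}$. This gives
$$\frac d{dt}\int_{B_R}\zeta^2|w|^2\le C\int_{B_R}\big(|D\zeta|^2|w|^2+\zeta^2|G|^2\big).$$
Use $|D\zeta|=\zeta+e^{-R}$ and Gronwall's inequality. ∎

Let $U\in H^1(B_1)$ be a stationary solution. Let $\mathcal J\subset L^2(Q_1)$ be the space of solutions of (3) with $A=D^2F(DU)$. It is closed by (4). Let $\mathcal P$ be the orthogonal projection onto $\mathcal J$.

**Lemma 2.** *For every $\eta>0$ there is $\delta>0$ with the following property. Let $\tilde F$ be admissible with the same $\lambda,\Lambda$, and equal to $F$ within distance $1$ of $DU(x)$ for a.e. $x\in B_1$. If $u$ solves (1) for $\tilde F$ in $Q_1$ and $\|u-U\|_{L^2(Q_1)}\le\delta$, then*
$$\|(I-\mathcal P)(u-U)\|_{L^2(Q_{1/2})}\le\eta\,\|u-U\|_{L^2(Q_1)}.$$

*Proof.* Otherwise there are counterexamples $u_j,\tilde F_j$ with $\delta_j=\|u_j-U\|_{L^2(Q_1)}\to0$. The functions $w_j=(u_j-U)/\delta_j$ solve (3) with
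$$A_j=\int_0^1D^2\tilde F_j(DU+\sigma\delta_jDw_j)\,d\sigma .$$
By (4), along a subsequence $w_j\rightharpoonup w$ in $L^2(Q_1)$ and $\delta_jDw_j\to0$ a.e. Hence $A_j\to D^2F(DU)$ boundedly and a.e., so $w\in\mathcal J$. It follows that $\mathcal Pw_j\rightharpoonup w$. By compactness, both $w_j$ and $\mathcal Pw_j$ converge to $w$ in $L^2(Q_{1/2})$, a contradiction. ∎

## 3. Proof of Theorem A

**Step 1: a hyperbolic splitting.** On $L^2(Q_1)$ define $\mathcal Rw(x,t)=2w(x/2,t/4)$. This bounded operator maps solutions of (1) to solutions and fixes $U$. It preserves $\mathcal J$, because $D^2F(DU)$ is $0$-homogeneous. By Section 2, $\mathcal R\mathcal P$ is compact.

Choose $\kappa\in(0,1)$ so that $\mathcal L=\kappa^{-1}\mathcal R\mathcal P$ has no spectrum on the unit circle. Then $L^2(Q_1)=E\oplus E'$, where the invariant subspaces $E$ and $E'$ correspond to the spectrum outside and inside the circle. The space $E$ is finite-dimensional and contains the constants. Let $\pi$ be the projection onto $E$ along $E'$. There are $\eta\in(0,1)$ and an equivalent norm such that $|w|_*=\max\{|\pi w|_*,|w-\pi w|_*\}$ and
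$$|\mathcal Le|_*\ge(1+2\eta)|e|_*\quad(e\in E),\qquad|\mathcal Le'|_*\le(1-\eta)|e'|_*\quad(e'\in E').$$

Since $E=\mathcal LE\subset\mathcal J$, the operator $\mathcal R$ is an automorphism of $E$. For $e\in E$, the functions $2^k(\mathcal R^{-k}e)(2^{-k}x,4^{-k}t)$ on $Q_{2^k}$ are consistent extensions of $e$. They define a solution of the linearized system on $\mathbb R^n\times(-\infty,0)$, still denoted by $e$. By (4), for some $m$,
$$\sup_{-1\le t\le0}\|e(t)\|_{L^2(B_R)}+\|De\|_{L^2(Q_R)}\le CR^m|e|_*\qquad(R\ge1).\tag{5}$$

**Step 2: a family of smooth data.** Put $R=T^{-1/2}\operatorname{dist}(0,\partial\Omega)$ and $\varepsilon=1/R$. For $e\in E$ with $|e|_*\le2$, let $v^e=U+\varepsilon e$. Then $v^e_t=\operatorname{div}(DF(Dv^e)+G^e)$, where
$$G^e=DF(DU)+\varepsilon D^2F(DU)De-DF(DU+\varepsilon De).$$
As $\varepsilon\to0$, the function $\varepsilon^{-1}\sup_e|G^e|$ tends to zero a.e. It is dominated by $C\sum_i|De_i|$ for a basis $(e_i)$ of $E$. By (5) and dominated convergence,
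$$\sup_e\int_{-1}^0\!\int_{\mathbb R^n}e^{-2|x|}|G^e|^2=o(\varepsilon^2).$$

Approximating $U$ and the $e_i(\cdot,-1)$, choose $g^e\in C_c^\infty(B_R)$, affine in $e$, with $\|g^e-v^e(-1)\|_{L^2(B_R)}\le\varepsilon^2$. Let $u^e$ be the flow in $T^{-1/2}\Omega$ that starts from $g^e$ at time $-1$. By contractivity, $u^e$ depends continuously on $e$, and $\|u^e(t)\|_{L^2}$ is bounded by a power of $R$. Lemma 1 gives
$$\sup_e\|u^e-U-\varepsilon e\|_{L^2(Q_1)}=o(\varepsilon).$$

Define continuous maps
$$w_k(e)=\varepsilon^{-1}\kappa^{-k}(\mathcal R^ku^e-U),\qquad k\ge0 .$$
They satisfy $w_{k+1}-\mathcal Lw_k=\kappa^{-1}\mathcal R(I-\mathcal P)w_k$. For all small $T$, the last estimate and Lemma 2 therefore give, for all $k$ and $e$,
$$|w_0(e)-e|_*<1,\qquad\quad|w_k(e)|_*\le1\ \Longrightarrow\ |w_{k+1}(e)-\mathcal Lw_k(e)|_*\le\eta.\tag{6}$$

**Step 3: degree.** Put $O_{-1}=\{e\in E:|e|_*<2\}$ and $O_k=\{e\in O_{k-1}:|\pi w_k(e)|_*<1\}$. We claim that, for all $k\ge0$,
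$$|w_k|_*\le1\text{ on }\overline{O_k},\qquad|\pi w_k|_*=1\text{ on }\partial O_k,\qquad\deg(\pi w_k,O_k,0)=\pm1 .$$

On $\partial O_{-1}$, (6) shows that $|\pi w_0|_*>1$ and that the linear homotopy from $\pi w_0$ to the identity avoids $0$. Also $|w_0-\pi w_0|_*<1$ everywhere. The case $k=0$ follows by excision.

Assume the claim for $k$. On $\overline{O_k}$, the $E'$-component of $w_{k+1}$ has norm at most $(1-\eta)+\eta=1$. On $\partial O_k$ we have $|\mathcal L\pi w_k|_*\ge1+2\eta$. Hence $|\pi w_{k+1}|_*\ge1+\eta$ there, and the linear homotopy from $\pi w_{k+1}$ to $\mathcal L\pi w_k$ avoids $0$. Thus $\overline{O_{k+1}}\subset O_k$. Since $\mathcal L|_E$ is invertible, excision proves the claim for $k+1$.

The compact sets $\overline{O_k}$ are therefore nonempty and nested. For $e$ in their intersection,
$$\|\mathcal R^ku^e-U\|_{L^2(Q_1)}\le C\kappa^k\quad\text{for all }k .$$
By (4), $\|u^e(\cdot,0)-U\|_{L^2(B_r)}=o(r^{1+n/2})$. The flow $u(x,t)=\sqrt T\,u^e(x/\sqrt T,\,t/T-1)$ proves (i).

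**Proof of (ii).** If $n\le2$ or $N=1$, then $Du$ is locally Hölder continuous [NS, Na], and Schauder theory gives smoothness.

Let $n\ge3$ and $N\ge2$, and let $F_{\rm MS},U_{\rm MS}$ be the Mooney–Savin example. Define $F(X)$ as $F_{\rm MS}$ of the upper left $2\times3$ block of $X$, plus the sum of the squares of the other entries. Then $U=(U_{\rm MS}(x_1,x_2,x_3),0)$ is a nonlinear one-homogeneous stationary solution. For the flow given by (i), $u(\cdot,T)$ is not differentiable at $0$. ∎

## 4. Homogeneous minimizers of nearly optimal degree

Fix $n$ and $\alpha$ as in Theorem B. Write $x=r\omega$ with $\omega\in\mathbb S=\mathbb S^{n-1}$.

### 4.1. The map and its stress

Let the components of $Y_k$ be an orthogonal basis of the spherical harmonics of degree $k$, normalized so that
$$Y_k(\omega)\cdot Y_k(\omega')=Z_k(c),\qquad c=\omega\cdot\omega'.$$
Here $Z_k$ is the Gegenbauer polynomial with $Z_k(1)=1$. On $[-1,1]$ we have $|Z_k|\le1$, so $|Z_k'|\le k^2$ by Markov's inequality. With $k'=k+n-2$, we have $|\nabla_{\mathbb S}Y_k|^2=kk'$.

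For $k\ge2$ set
$$P_k^-=kY_k\otimes\omega+\nabla_{\mathbb S}Y_k,\qquad P_k^+=k'Y_k\otimes\omega-\nabla_{\mathbb S}Y_k .$$
These are the restrictions to $\mathbb S$ of the gradients of the harmonic maps $r^kY_k$ and $-r^{-k'}Y_k$. Hence the entries of $P_k^\pm$ are spherical harmonics of degree $k\pm1$, and
$$\operatorname{div}(r^{\alpha-1}P_k^-)=k(\alpha-k)r^{\alpha-2}Y_k,\qquad\operatorname{div}(r^{\alpha-1}P_k^+)=k'(\alpha+k')r^{\alpha-2}Y_k .$$
The products of these fields at $\omega$ and $\omega'$ are rotation invariant, so they are multiples of zonal harmonics. Evaluating at $\omega=\omega'$ gives
$$P_k^-(\omega)\cdot P_k^-(\omega')=k(k+k')Z_{k-1}(c),\qquad P_k^+(\omega)\cdot P_k^+(\omega')=k'(k+k')Z_{k+1}(c),$$
and $P_k^+(\omega)\cdot P_k^-(\omega')=0$.

Define
$$P_k=\frac{(k'+\alpha)P_k^--(k-\alpha)P_k^+}{k+k'},\qquad S_k=\frac{k'+\alpha}kP_k^-+\frac{k-\alpha}{k'}P_k^+ .$$
Then $D(r^\alpha Y_k)=r^{\alpha-1}P_k$ and $\operatorname{div}(r^{\alpha-1}S_k)=0$ for $x\neq0$. Moreover,
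$$S_k(\omega')\cdot P_k(\omega)=(k'+\alpha)^2Z_{k-1}(c)-(k-\alpha)^2Z_{k+1}(c).\tag{7}$$

Let $q_0=1$ and $q_k=q_{k-2}\big(\frac{k-\alpha}{k'+\alpha}\big)^2$ for even $k\ge2$. Taking direct sums over $k=2,4,\dots,m$, put
$$U=r^\alpha\bigoplus_kY_k,\qquad P=\bigoplus_kP_k,\qquad S=\bigoplus_k\frac{q_{k-2}}{(k'+\alpha)^2}S_k .$$
Then $DU=r^{\alpha-1}P$, and (7) telescopes:
$$S(\omega')\cdot P(\omega)=c-q_mZ_{m+1}(c)=:h(c).\tag{8}$$
Since $\log(q_k/q_{k-2})=-2(n-2+2\alpha)/k+O(k^{-2})$, we have
$$q_m=O\big(m^{-(n-2+2\alpha)}\big)=o(m^{-2}).$$
The last step is where $\alpha>2-n/2$ enters. Fix $m$ so large that the odd polynomial $h$ satisfies $h'\ge\frac12$ on $[-1,1]$. This fixes $N$. Note that $U\in H^2_{\rm loc}(\mathbb R^n)$.

### 4.2. A convex integrand

Let $K=\{\sigma P(\omega):\sigma>0,\ \omega\in\mathbb S\}$. The product $P(\omega')\cdot P(\omega)$ is an odd polynomial in $c$. So for small $\varepsilon>0$, the odd map $\tilde S=S-\varepsilon P$ satisfies $\tilde S(\omega')\cdot P(\omega)=\tilde h(c)$, where $\tilde h$ is odd and $\tilde h'>0$ on $[-1,1]$.

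Consider the seminorm $\mathcal N(X)=\max_{\omega'}\tilde S(\omega')\cdot X$. At $X=\sigma P(\omega)$, the maximum is attained only at $\omega$ and is nondegenerate. By the implicit function theorem, the maximizer $\omega(X)$ is unique and smooth on an open cone $\mathcal V\supset K$ not containing $0$. There $\mathcal N$ is smooth and $D\mathcal N(X)=\tilde S(\omega(X))$. The function
$$F^0(X)=\frac\varepsilon2|X|^2+\frac{\mathcal N(X)^2}{2\tilde h(1)}$$
is $2$-homogeneous, satisfies $D^2F^0\ge\varepsilon I$, and has
$$DF^0(\sigma P(\omega))=\sigma S(\omega).\tag{9}$$

To smooth it, average $F^0(OX)$ over $O\in SO(Nn)$ against a smooth probability density concentrated near the identity. The average $\bar F$ is $2$-homogeneous and smooth off $0$, with $D^2\bar F\ge\varepsilon I$. It tends to $F^0$ in $C^2_{\rm loc}(\mathcal V)$ as the density concentrates.

Let $\chi$ be a $0$-homogeneous cutoff, smooth off $0$, equal to $1$ near $K$ and supported in $\mathcal V\cup\{0\}$. For a sufficiently concentrated density, $F^1=\bar F+\chi(F^0-\bar F)$ is smooth off $0$, satisfies (9), and has $D^2F^1\ge\frac\varepsilon2I$.

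### 4.3. Penalizing angular derivatives

Let $\Pi_\omega$ be the orthogonal projection of $\mathbb R^{N\times n}$ onto the orthogonal complement of
$$\operatorname{span}\{\partial_iDU(\omega):1\le i\le n\}+\mathbb R^N\otimes\omega .$$
By equivariance this space has constant dimension, so $\Pi_\omega$ is smooth in $\omega$. Since $\alpha\ne1$, the span contains $P(\omega)$ as well as its tangential derivatives. Thus $\Pi P=0$ and $(d\Pi)P=-\Pi\,dP=0$.

It follows that the $2$-homogeneous map $\Phi(X)=\chi(X)|X|\,\Pi_{\omega(X)}X$ satisfies $\Phi=0$ and $D\Phi=|X|\Pi_{\omega(X)}$ on $K$. For $0<\eta\le1$ put
$$\Psi_\eta(X)=\sqrt{\eta^2|X|^4+|\Phi(X)|^2}-\eta|X|^2 .$$
Any smooth nonvanishing vector function $f$ satisfies $D^2|f|\ge\frac f{|f|}\cdot D^2f$. Hence $D^2\Psi_\eta\ge-CI$ with $C$ independent of $\eta$. On $K$ we have $D\Psi_\eta=0$ and $D^2\Psi_\eta=\eta^{-1}\Pi_{\omega(X)}$.

Therefore $F^2=F^1+\frac\varepsilon{4C}\Psi_\eta$ is $2$-homogeneous, smooth off $0$, satisfies (9), and has $D^2F^2\ge\frac\varepsilon4I$. Moreover,
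$$D^2F^2(DU(x))=A_0(\omega)+\gamma\Pi_\omega=:A_\gamma(\omega).\tag{10}$$
Here $A_0=D^2F^1(P)$ is fixed, while $\gamma=\varepsilon/(4C\eta)$ can be made arbitrarily large. We choose $\gamma$ in Lemma 4.

Finally, mollify $F^2$ at a small scale and glue the result to $F^2$ with a cutoff in $\frac12<|X|<1$. This gives an admissible $F$ with $F=F^2$ for $|X|\ge1$. Multiply $U$ by a positive constant so that $|DU|\ge2$ in $B_1$.

In $B_1$, the field $DF(DU)$ is then a multiple of $r^{\alpha-1}S$. It is divergence-free, also across $0$ because $\alpha-1>1-n$. By convexity $U$ is a minimizer, which proves Theorem B(i).

## 5. Stability of the singularity

Let $\mathcal J_0$ be the span of the constant maps, $U$, and $\partial_1U,\dots,\partial_nU$. This is a finite-dimensional, dilation-invariant subspace of $H^1_{\rm loc}$. Every $w\in\mathcal J_0$ satisfies
$$\Pi Dw=0,\qquad\operatorname{div}(A_\gamma Dw)=0\quad\text{for all }\gamma\ge0 .$$
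The second identity follows from $A_0DU=DF^1(DU)$ and $A_0D\partial_iU=\partial_i[DF^1(DU)]$.

**Lemma 3.** *If $w\in H^1(\mathbb S;\mathbb R^N)$ and $\Pi_\omega\nabla_{\mathbb S}w=0$ a.e., then $w\in\mathcal J_0|_{\mathbb S}$.*

*Proof.* We first show:

$(*)$ If $M$ is symmetric, $M\omega\cdot\omega=0$ and $\sum M_{ij}\partial_i\partial_jU(\omega)=0$, then $M=0$.

The components of $U$ span all functions $r^{\alpha-2}Bx\cdot x$ with $B$ symmetric and traceless. For all such $B$, the hypothesis therefore gives
$$2M:B+4(\alpha-2)M\omega\cdot B\omega+(\alpha-2)(B\omega\cdot\omega)\operatorname{tr}M=0 .$$
Taking $B=M\omega\otimes\omega+\omega\otimes M\omega$ gives $4(\alpha-1)|M\omega|^2=0$. Then $B=I-n\,\omega\otimes\omega$ gives $(2+(2-\alpha)(n-1))\operatorname{tr}M=0$. Finally $B=M$ gives $M=0$. This proves $(*)$.

The assumption on $w$ means that
$$dw=\sum_iX_i\,d(\partial_iU)\quad\text{on }\mathbb S$$
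for some $X:\mathbb S\to\mathbb R^n$. Let $(e_a)$ be a local orthonormal tangent frame, and let $\odot$ denote the symmetric product. By $(*)$ applied to $X\odot e_a$, the field $X$ is unique and lies in $L^2$.

Taking the exterior derivative in distributions gives $D^2U[\partial_aX,e_b]=D^2U[\partial_bX,e_a]$. The injective linear map in $(*)$ has a left inverse that is smooth in $\omega$, so
$$\partial_aX\odot e_b=\partial_bX\odot e_a\qquad(a\ne b).$$
Comparing entries in the basis $(e_1,\dots,e_{n-1},\omega)$ shows that $dX=\beta\,d\omega$ for one scalar distribution $\beta$. Then $d\beta\wedge d\omega=0$, so $\beta$ is constant because $n-1\ge2$. Thus $X=\beta\omega+\xi$ with $\xi$ constant. By Euler's relation,
$$dw=d\big(\beta(\alpha-1)U+\xi\cdot\nabla U\big).\qquad∎$$

Write $d_r(w)=\operatorname{dist}_{L^2(B_r)}(w,\mathcal J_0)$.

**Lemma 4.** *If $\gamma$ is large enough, every $w\in H^1(B_1)$ with $\operatorname{div}(A_\gamma Dw)=0$ satisfies $d_{1/2}(w)\le\frac1{16}d_1(w)$.*

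*Proof.* Otherwise, after subtracting elements of $\mathcal J_0$, there are $\gamma_j\to\infty$ and solutions $w_j$ with $\|w_j\|_{L^2(B_1)}=1$ and $d_{1/2}(w_j)>\frac1{16}$.

For a radial cutoff $\zeta$ we have $\Pi(w_j\otimes D\zeta)=0$. Testing with $\zeta^2w_j$ therefore gives
$$\int\zeta^2\big(|Dw_j|^2+\gamma_j|\Pi Dw_j|^2\big)\le C_\zeta ,$$
with $C_\zeta$ independent of $j$. A subsequence converges weakly in $H^1_{\rm loc}(B_1)$ and strongly in $L^2_{\rm loc}(B_1)$. Its limit $w$ satisfies $\Pi Dw=0$ and $d_{1/2}(w)\ge\frac1{16}$.

By Lemma 3, there are $r\in(\frac12,1)$ and $v\in\mathcal J_0$ with $w=v$ on $\partial B_r$. Test the equation for $w_j-v$ with $(w-v)\mathbf 1_{B_r}$. The term containing $\gamma_j$ vanishes, since $\Pi D(w-v)=0$. In the limit,
$$\int_{B_r}A_0D(w-v)\cdot D(w-v)=0 .$$
So $w=v$ in $B_r$, a contradiction. ∎

Fix such a $\gamma$, and with it $F$. Let $\mathcal J$ and $\mathcal P$ be as in Section 2.

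**Lemma 5.** *For $w\in\mathcal J$ and $r\le\frac12$ there is $v\in\mathcal J_0$ with $\|w-v\|_{L^2(Q_r)}\le Cr^4\|w\|_{L^2(Q_1)}$.*

*Proof.* Let $\|w\|_{L^2(Q_1)}=1$. The coefficients are symmetric and independent of $t$. Mollifying in time and testing with $\zeta^2w_t$, for a cutoff $\zeta$, bounds $w_t$ in $L^2(Q_\rho)$ for every $\rho<1$. Also $w_t$ solves the same system.

Iterating this and using (4), we find that $w(t)$ and $w_t(t)$ are bounded in $H^1(B_{1/2})$ for $-\frac14\le t\le0$. By the Sobolev and Hölder inequalities,
$$\|w_t(t)\|_{L^2(B_r)}\le Cr.\tag{11}$$

In $B_r$ write $w(0)=w'+w''$, where $w''\in H_0^1(B_r)$ solves $\operatorname{div}(A_\gamma Dw'')=w_t(0)$. By (11) and Poincaré's inequality, $\|w''\|_{L^2(B_r)}\le Cr^3$. Lemma 4, rescaled, applies to $w'$. Hence
$$d_{r/2}(w(0))\le\tfrac1{16}d_r(w(0))+Cr^3 ,$$
and iteration gives $d_r(w(0))\le Cr^3$. By (11), also $\|w(t)-w(0)\|_{L^2(B_r)}\le Cr^3$ for $-r^2\le t\le0$. Integrating in time finishes the proof. ∎

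### Proof of Theorem B(ii)

For $L\ge1$ put $F_L(X)=L^{-2}F(LX)$. These integrands have the same $\lambda,\Lambda$ as $F$, and they equal $F$ for $|X|\ge1$. So Lemma 2 applies to all of them. We prove (ii) uniformly for this family.

Let $u$ solve (1) for $F_L$, with $\|u-U\|_{L^2(Q_1)}\le\delta$. Let $\theta\le\frac14$. Lemma 2 and Lemma 5, applied to $\mathcal P(u-U)$, give an element
$$v=b+(\mu-1)U-\xi\cdot\nabla U\in\mathcal J_0$$
with
$$\|u-U-v\|_{L^2(Q_{2\theta})}\le C\theta^4\delta+o(\delta)\qquad(\delta\to0).$$
Since $\mathcal J_0$ is finite-dimensional, we may take $|b|+|\mu-1|+|\xi|\le C_\theta\delta$. Since $U\in H^2_{\rm loc}$,
$$\|b+\mu U(\cdot-\xi)-U-v\|_{L^2(B_1)}\le C_\theta\delta^2 .$$

Set
$$\tilde u(x,t)=\mu^{-1}\theta^{-\alpha}\big(u(\xi+\theta x,\theta^2t)-b\big).$$
This function solves (1) for $F_{L'}$, where $L'=L\mu\theta^{\alpha-1}$. For small $\delta$ we have $|\xi|\le\theta$ and $\mu\ge\frac12$, so
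$$\|\tilde u-U\|_{L^2(Q_1)}\le C\theta^{3-n/2-\alpha}\delta+C_\theta\,o(\delta).$$
Because $\alpha<\min\{1,3-n/2\}$, we can fix $\theta$ with $C\theta^{3-n/2-\alpha}\le\frac14$ and $\theta^{\alpha-1}\ge2$. Then, for all sufficiently small $\delta$,
$$L'\ge1,\qquad\|\tilde u-U\|_{L^2(Q_1)}\le\delta/2 .$$

Iterating, we obtain solutions
$$u_k(x,t)=\mu_k^{-1}\theta^{-k\alpha}\big(u(x_k+\theta^kx,\theta^{2k}t)-b_k\big)$$
with
$$\|u_k-U\|_{L^2(Q_1)}\le2^{-k}\delta,\qquad\theta^{-k}|x_{k+1}-x_k|+|\mu_{k+1}/\mu_k-1|\le C2^{-k}\delta .$$
Hence $\mu_k\to\mu_*>0$ and $x_k\to x_*\in B_{1/2}$, with $|x_k-x_*|=o(\theta^k)$. By (4), $u_k(\cdot,0)\to U$ in $L^2(B_{1/2})$. Therefore
$$\|u(\cdot,0)-b_k-\mu_*U(\cdot-x_*)\|_{L^2(B_{\theta^k/4}(x_*))}=o\big(\theta^{k(\alpha+n/2)}\big).$$
So $u(\cdot,0)$ has a singularity of type $U$ at $x_*$. ∎

### Proof of Theorem B(iii)

Take $d\le1$ with $B_d\subset\Omega$, and let $u$ be the flow of $g_0=U\mathbf 1_{B_d}$. For small $\rho$ put
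$$u^\rho(x,t)=\rho^{-\alpha}u(\rho x,\rho^2t),\qquad R=d/\rho,\qquad L=\rho^{\alpha-1}.$$
Both $u^\rho$ and $U$ solve (1) for $F_L$ in $B_R$, and they agree there at $t=0$. Their $L^2(B_R)$ norms are bounded by a power of $R$. By Lemma 1,
$$\sup_{0\le t\le2}\|u^\rho(t)-U\|_{L^2(B_1)}\to0\qquad(\rho\to0).$$
Fix $\rho$ so that this quantity is strictly below the threshold in (ii). By contractivity, it stays below the threshold for all $g$ in an $L^2$ neighbourhood of $g_0$. Apply (ii) on $B_1\times(t-1,t)$ for each $t\in[1,2]$, and take $T=\rho^2$. ∎

### Proof of the Corollary

Fix $2<s'<s$. Choose $\alpha<\beta$ so close to $2-\frac n2$ that Theorem B applies and
$$\beta<\min\{1,\ s'-\tfrac n2,\ 2-\tfrac np\},$$
with $\beta<0$ if $n\ge5$. By Sobolev embedding, a function in $H^{s'}_{\rm loc}$ or $W^{2,p}_{\rm loc}$ has $L^2$ mean oscillation $O(r^\beta)$ on $B_r(x_*)$. The same holds for Lipschitz functions, and for bounded functions if $\beta<0$.

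At a singularity of type $U$, the mean oscillation is at least $cr^\alpha$. So Theorem B(iii) excludes all these classes for $T\le t\le2T$. Finally, $H^{s,s/2;\varphi}\subset L^2_tH^{s'}_x$. ∎

## 6. Proof of Theorem C

Put $\nu=n/2$. For $z\in\mathbb C\setminus\{0,1\}$ define the open convex cone
$$\mathcal C(z)=\Big\{v\in\mathbb C:\ \operatorname{Re}\frac v{1-z}<0<\operatorname{Re}\frac v{z(1-z)}\Big\}.$$

**Lemma 6.** *There is a smooth curve $z:[0,\infty)\to\mathbb C\setminus\{0,1\}$ such that $z(0)=i$, $z'(0)\in\mathcal C(i)$, $z(s)=-ib/s$ for large $s$ and some $b>0$, and*
$$sz'+\nu(z-i)\in\mathcal C(z)\qquad(s>0).\tag{12}$$

*Proof.* Consider the spiral $\Gamma(\vartheta)=ie^{(2+i)\vartheta}=p+iq$ for $0\le\vartheta\le\pi$. Since $p\le0$ and $|\Gamma|\ge1$,
$$|1-\Gamma|^2\operatorname{Re}\frac{\Gamma'}{1-\Gamma}=2p-q-2|\Gamma|^2<0 .$$
Also
$$|1-\Gamma|^2\operatorname{Re}\frac{\Gamma'}{\Gamma(1-\Gamma)}=2+e^{2\vartheta}(2\sin\vartheta-\cos\vartheta)\ge1,$$
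because the middle expression equals $1$ at $0$ and has derivative $5e^{2\vartheta}\sin\vartheta$. Thus $\Gamma'\in\mathcal C(\Gamma)$.

By openness, there is $\vartheta_0\in(0,\pi)$ with $\Gamma-i\in\mathcal C(\Gamma)$ for $0<\vartheta\le\vartheta_0$. For $0\le s\le1$ put
$$z(s)=\Gamma(\vartheta(s)),\qquad\vartheta(s)=\tfrac{\vartheta_0}2s+\big(\pi-\tfrac{\vartheta_0}2\big)s^j .$$
Where $\vartheta\le\vartheta_0$, both terms in (12) lie in the cone. Where $\vartheta\ge\vartheta_0$, we have $s\vartheta'\ge j\vartheta_0/2$. So (12) also holds there if the integer $j$ is large.

For $s\ge1$ put $z=-iy(s)$. Here $y>0$ is smooth, $y(1)=e^{2\pi}$, $sy'\ge-\frac12$, and $y=b/s$ for large $s$. Such a $y$ is obtained by first decreasing slowly in $\log s$ to a value below $\frac12$. The left side of (12) is $-i(sy'+\nu(1+y))$, a positive multiple of $-i$. We have $-i\in\mathcal C(-iy)$, since
$$\operatorname{Re}\frac{-i}{1+iy}<0<\operatorname{Re}\frac1{y(1+iy)} .$$

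Finally, round the corner at $s=1$ by a local mollification. This preserves (12), because the condition is open in $(s,z,z')$ and convex in $z'$. ∎

Define
$$\ell=\frac{sz'+\nu(z-i)}{1-z},\qquad W(s)=\exp\int_0^s\ell(s')\frac{ds'}{s'},\qquad\hat a(s)=\frac{sz}{4\ell}.$$
The function $\ell/s$ is smooth on $[0,\infty)$, with value $(1+\nu)z'(0)/(1-i)$ at $0$. By Lemma 6, $\operatorname{Re}(\ell/s)<0$ and $\operatorname{Re}\hat a>0$ on $[0,\infty)$.

For small $\sigma=1/s$,
$$\ell=\frac{-i\,(\nu+(\nu-1)b\sigma)}{1+ib\sigma}.$$
Hence $\hat a$ is smooth in $\sigma$ and equals $b/(4\nu)>0$ at $\sigma=0$. Also $W=s^{-i\nu}V(\sigma)$, where $V$ is smooth, $V(0)\ne0$, and $(\log|V|)'(0)=\nu b\ne0$.

So $|W|^2$ is a diffeomorphism from $[0,\infty]$, with coordinate $\sigma$ at infinity, onto a compact interval. On that interval define $a$ by $a(|W|^2)=\hat a$. Extend $a$ smoothly to $\mathbb R$, with positive real part and constant outside a compact set.

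With $\tau=-t$ and $s=|x|^2/\tau$, set
$$u=\tau^{-i\nu}W(s).$$
Then $a(|u|^2)\nabla u=\frac12\tau^{-i\nu-1}zW\,x$. Therefore
$$\operatorname{div}\big(a(|u|^2)\nabla u\big)=\tau^{-i\nu-1}(sz'+\ell z+\nu z)W=\tau^{-i\nu-1}(\ell-i\nu)W=u_t .$$
For large $s$ we have $u=|x|^{-in}V(\tau/|x|^2)$. This gives smoothness up to $t=0$ away from the origin, and the stated final value. ∎

## 7. Proof of Theorem D

**(a) implies (b).** Take the solution of Theorem C. If $N>2$, add zero components that solve the heat equation. This solution is discontinuous at $(0,0)$ and satisfies $u(\rho x,\rho^2t)=\rho^{-in}u(x,t)$.

Extend it smoothly to $\mathbb R^{n+1}\setminus\{0\}$ with the same homogeneity. A parabolic dyadic partition of unity shows that on $Q_1$ it coincides with
$$\tilde u=\sum_{j\ge0}2^{ijn}f(2^jx,4^jt)$$
for some $f\in C_c^\infty$. The Fourier transform of $\tilde u$ is bounded by
$$\sum_{j\ge0}2^{-j(n+2)}|\hat f(2^{-j}\xi,4^{-j}\eta)|\le C\varrho^{-n-2}.$$
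Hence $\tilde u\in H^{s,s/2;\varphi}$ whenever $\int_1^\infty y^{2s-n-3}\varphi^2(y)\,dy<\infty$. This integral converges exactly when (b) fails.

**(b) implies (a).** If $s>1+n/2$, the Sobolev embedding suffices. Let $s=1+n/2$, and extend $u$ to an element of $H^{s,s/2;\varphi}(\mathbb R^{n+1})$.

Let $u_j$ be the part of $u$ with frequencies $2^j\le\varrho<2^{j+1}$, and put $a_j=2^{js}\|u_j\|_{L^2}$. Then $\sum\varphi(2^j)^2a_j^2<\infty$. By the Cauchy–Schwarz inequality,
$$\|Du_j\|_\infty\le C2^ja_j,\qquad\|\partial_tu_j\|_\infty\le C4^ja_j .$$
Let $\Theta_k$ be the supremum of the $L^2$ mean oscillation of $u$ over all parabolic cylinders of radius $2^{-k}$. Using the derivative bounds for $j\le k$ and the $L^2$ norms for $j>k$, we get
$$\Theta_k\le C\sum_j2^{-|j-k|}a_j .$$
Slow variation gives $\varphi(2^k)\le C2^{|j-k|/2}\varphi(2^j)$. By Young's inequality, $\sum\varphi(2^k)^2\Theta_k^2<\infty$. Condition (b) says that $\sum\varphi(2^k)^2=\infty$, so $\liminf\Theta_k=0$.

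We now use the $\varepsilon$-regularity theorem for (2) [GG, GS]. It provides $\varepsilon_0,R_0>0$ such that, if the $L^2$ mean oscillation of a weak solution on a cylinder of radius $R\le R_0$ in its domain is below $\varepsilon_0$, then the mean oscillation on the cylinder of radius $r<R$ with the same vertex is at most $C(r/R)^{1/2}$.

For arbitrarily small $R=2^{-k}$, this hypothesis holds on all cylinders of radius $R$ in $Q_1$. By Campanato's criterion, $u$ is locally Hölder continuous on $B_1\times(-1,0]$. ∎
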